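\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\pp}{\partial_{\textup{p}}}
\newcommand{\Ba}{\mathcal{B}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\Na}{\mathcal{N}}
\newcommand{\Za}{\mathcal{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}

\title{Homogenization of flame propagation in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove homogenization, in every dimension, of the initial value problem for a flame in a general periodic medium, when the width of the flame is at most of the order of the period. This includes the parabolic Bernoulli free boundary problem. The front can be pinned in this regime, and earlier results concern planar fronts or one space dimension. The whole family of solutions converges for all but countably many levels of an arbitrary initial profile, and for every initial datum with convex superlevel sets. The main tool is a comparison principle between limits taken along two unrelated sequences of scales. Its proof uses no effective boundary condition. It reduces the contact between two fronts to a problem on a lattice, which is solved by induction on the dimension of the facets.
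\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the limit $\ep,\delta\to0$ of the reaction-diffusion equation
\begin{equation}\label{e.flame}
\begin{cases}
\pt_t u=\Delta u-Q\left(\frac{x}{\ep}\right)^2\beta_\delta(u)&\textup{in }\R^d\times(0,\infty),\\
u(\cdot,0)=u_0&\textup{in }\R^d,
\end{cases}
\qquad \beta_\delta(u):=\frac1\delta\beta\left(\frac u\delta\right).
\end{equation}
Here $Q$ is positive, H\"older continuous and $\Z^d$-periodic. The reaction $\beta$ is Lipschitz, positive on $(0,1)$ and zero elsewhere, with $\int\beta=\frac12$. It is nondecreasing on $[0,b]$ and nonincreasing on $[b,1]$ for some $b\in(0,1)$. Initial data are always continuous, nonnegative and compactly supported, and solutions are bounded and classical.

Equation \eqref{e.flame} models a premixed flame of width $\delta$ in a medium of period $\ep$. Sending $\delta\to0$ first leads to the parabolic Bernoulli problem
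\begin{equation}\label{e.fbp}
\begin{cases}
\pt_t u=\Delta u&\textup{in }\{u>0\},\\
|\nabla u|=Q\left(\frac x\ep\right)&\textup{on }\pt\{u>0\}.
\end{cases}
\end{equation}
Following Caffarelli and V\'azquez \cite{CV}, by a \emph{limit solution} of \eqref{e.fbp} we mean a locally uniform limit of solutions of \eqref{e.flame} along some sequence $\delta\to0$, with $\ep$ fixed.

We are interested in the regime
\begin{equation}\label{e.regime}
\ep\to0,\qquad \delta/\ep\to\tau\in[0,\infty).
\end{equation}
Such a flame is too thin to average the medium, and the oscillations of $Q$ can pin it. Uniform estimates give convergent subsequences. The question is whether the limit depends on the subsequence. Our main result answers it in every dimension, with no structural assumption on $Q$. We write
\[
u_0\prec v_0\quad\textup{if}\quad u_0<v_0\textup{ on }\supp u_0 .
\]

\begin{theorem}\label{t.main}
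Fix $\tau\in[0,\infty)$. The solutions of \eqref{e.flame} converge locally uniformly on $\R^d\times[0,\infty)$ in the limit \eqref{e.regime} in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item $u_0=(g-\lambda)_+$, where $g$ is any continuous function tending to zero at infinity and $\lambda>0$ lies outside a countable set depending only on $g,Q,\beta,\tau$.
\item $u_0\prec r\,u_0(x_0+(\cdot-x_0)/r)$ for some $x_0$ and all $r>1$. This holds whenever the superlevel sets of $u_0$ are convex.
\end{enumerate}
When $\tau=0$, any limit solutions of \eqref{e.fbp} with these data converge, as $\ep\to0$, to the same function.
\end{theorem}

Some restriction on the data is natural, since \eqref{e.fbp} can have several solutions even for constant $Q$, see \cite{PY}. Theorem \ref{t.main} follows from a comparison principle for subsequential limits.

\begin{definition}\label{d.limit}
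A \emph{$\tau$-limit} with data $u_0$ is a locally uniform limit on $\R^d\times[0,\infty)$ of solutions $u_j$ of \eqref{e.flame}, with parameters $(\ep_j,\delta_j)$ satisfying \eqref{e.regime} and with data $u_0(\cdot-x_j)$, where $x_j\to0$.
\end{definition}

\begin{theorem}\label{t.comparison}
Let $u$ and $v$ be $\tau$-limits with data $u_0\prec v_0$. Then $u\le v$ on $\R^d\times[0,\infty)$.
\end{theorem}

The point is that $u$ and $v$ may come from unrelated sequences $\ep_j$ and $\ep_j'$. The class of $\tau$-limits is invariant under spatial translations and parabolic dilations, so the limit in Theorem \ref{t.main} is a spatially homogeneous, order preserving evolution. We do not obtain a formula for its free boundary condition, nor a rate of convergence.

\subsection{Pinning, contact set and comparison between scales}
The usual route to homogenization is to derive an effective equation and prove uniqueness for it. Two difficulties stand in the way here. First, already in the stationary problem the interval of pinned slopes can be discontinuous along rational subspaces of any dimension \cite{F}, so one expects facets of many orientations and dimensions. Second, the motion of a facet involves an intermediate time scale. Heuristically, a step of height $\ep$ crosses a facet in a time of order $\ep$, and the passage of such steps may contribute at order one to the velocity.

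Facets also arise in the work of Feldman and Huang \cite{FH}, who homogenized the heat equation with the boundary condition $\pt_1u=f(u/\ep)$. When two solutions touch on a facet, the conditions at the touching point do not give a contradiction. They therefore work with the whole contact set, and use flatness to move the contact along the facet until a less degenerate condition applies. Their problem has one degenerate direction and an explicit limit equation.

We also work with the whole contact set, but compare the two microscopic problems directly. Near the contact set, the solution at scale $\ep'$ is described by finitely many local barriers. If the solution at scale $\ep$ reaches one of them, it has already reached a neighboring one. Theorem \ref{t.discrete} shows that this descent property alone rules out contact. In its proof the displacement between the two fronts is moved along a facet by means of the statement for facets of lower dimension. The intermediate time scale is handled by giving time two lattice coordinates.

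\subsection{Literature}
The singular limit $\delta\to0$ was studied by Berestycki, Caffarelli and Nirenberg \cite{BCN}, Caffarelli and V\'azquez \cite{CV}, and Caffarelli, Lederman and Wolanski \cite{CLW}. Viscosity solutions of the free boundary problem were developed by Kim \cite{K03}; see Abedin, Feldman and Stinson \cite{AFS} for recent work with variable $Q$.

The closest results on homogenization are those of Caffarelli, Lee and Mellet \cite{CLM04,CLM06,CLM07}, which treat plane-like pulsating fronts and one-dimensional problems. As noted in \cite{FH}, their analysis of the pinned evolution is one-dimensional. To our knowledge, convergence of the initial value problem in the regime \eqref{e.regime} was open for $d\ge2$, even in laminar media. The stationary problem was studied by Caffarelli and Lee \cite{CL} and Feldman \cite{F}, and the related comparison principles of Feldman and Smart \cite{FS} and Feldman and Po\v{z}\'ar \cite{FP} describe facets. Kim \cite{K08} homogenized a contact line model in which the boundary condition prescribes a finite velocity. No such velocity law is present in \eqref{e.fbp}.

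Several tools are borrowed. Space-time convolutions at a first contact time are used as in \cite{K03}, and the barriers of Lemma \ref{l.barrier} are standard. The proof of Lemma \ref{l.gradient} is the blow-up argument of \cite{AC,CLW}. Obtaining flatness by translating a test function goes back to Barles and Georgelin \cite{BG}. Lexicographic half-spaces and the removal of cycles appear in the theory of multi-dimensional energy games, see Jurdzi\'nski, Lazi\'c and Schmitz \cite{JLS} and \cite{CJLS}. We use no theorem from that theory.

\subsection{Organization of the paper}
Section \ref{s.prelim} collects notation, barriers and basic properties of $\tau$-limits. In Section \ref{s.hom} we deduce Theorem \ref{t.main} from Theorem \ref{t.comparison}. Section \ref{s.discrete} proves the discrete comparison principle and involves no PDE. Section \ref{s.patch} constructs the microscopic barriers, and Section \ref{s.comparison} proves Theorem \ref{t.comparison}. Two regularity estimates are given in the appendix.

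\section{Preliminaries}\label{s.prelim}

\subsection{Notations}
\begin{itemize}
\item We set $Q_-=\min Q$ and $Q_+=\max Q$. Euclidean balls $B_r(x)$ are open, and $\pp P$ is the parabolic boundary of a cylinder $P$.
\item The parabolic dilation of $\R^{d+1}$ is $D_\ep(y,s)=(\ep y,\ep^2s)$.
\item A function is \emph{$M$-regular} if $|u(x,t)-u(y,s)|\le M(|x-y|+|t-s|^{1/2})$. By Lemma \ref{l.regular}, solutions of \eqref{e.flame} have this property away from $t=0$, uniformly in $\ep$ and $\delta$.
\item If $u$ solves \eqref{e.flame}, then $w=\ep^{-1}u\circ D_\ep$ solves the \emph{cell equation} with parameter $\tau'=\delta/\ep$,
\begin{equation}\label{e.cell}
\pt_s w=\Delta w-Q(y)^2\beta_{\tau'}(w).
\end{equation}
This rescaling preserves $M$-regularity, and \eqref{e.cell} is invariant under translations by $\Z^{d+1}$.
\end{itemize}

\subsection{Barriers}

\begin{lemma}\label{l.barrier}
Let $\phi$ be smooth on a compact cylinder $P$ and let $a$ be positive and continuous on $P$. Consider the equation $\pt_tw=\Delta w-a^2\beta_\delta(w)$.
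\begin{enumerate}[label=(\roman*)]
\item Let $\kappa\in(0,1)$. For every sufficiently small $\theta>0$ there is a strictly increasing $\Gamma\in C^2(\R)$, depending only on $\beta,\kappa,\theta$, with $\Gamma(-\infty)=\theta$ and $\Gamma(s)-s_+$ bounded, which has the following property. If $\phi$ is supercaloric near $\{\phi\ge0\}$ and $|\nabla\phi|<\kappa a$ on $\{\phi=0\}$, then $\delta\Gamma(\phi/\delta)$ is a supersolution for all small $\delta$.
\item Suppose that $\phi$ is subcaloric and $|\nabla\phi|>a$ on $\{\phi=0\}$. Then, for small $\delta$, every supersolution $v\ge0$ with $v\ge\phi$ on $\pp P$ satisfies $v\ge\phi-C\delta$ in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w=\delta\Gamma(\phi/\delta)$ we have
\begin{equation}\label{e.chain}
\pt_tw-\Delta w+a^2\beta_\delta(w)=\Gamma'\,(\pt_t\phi-\Delta\phi)+\delta^{-1}\big(a^2\beta(\Gamma)-\Gamma''|\nabla\phi|^2\big).
\end{equation}

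(i) If $2\int_\theta^1\beta>\kappa^2$, there is a Lipschitz function $0\le\tilde\beta\le\beta$, positive exactly on $(\theta,1)$, with $2\int\tilde\beta=\kappa^2$. Let $\Gamma$ solve $\Gamma'=\kappa^{-1}(2\int_\theta^\Gamma\tilde\beta)^{1/2}$ with $\Gamma(0)=1$. The right side is $O(\Gamma-\theta)$, so $\Gamma>\theta$ everywhere. Also $\Gamma''=\kappa^{-2}\tilde\beta(\Gamma)$, and $\Gamma'=1$ on $[0,\infty)$. Choose $c>0$ so that $\phi$ is supercaloric on $\{\phi\ge-c\}$ and $|\nabla\phi|\le\kappa a$ on $\{|\phi|\le c\}$. On $\{\phi\ge-c\}$ both terms in \eqref{e.chain} are nonnegative. On $\{\phi<-c\}$ the first term is bounded, while the bracket in the second tends uniformly to $a^2\beta(\theta)>0$.

(ii) Choose $\kappa>1$ with $|\nabla\phi|\ge\kappa a$ near $\{\phi=0\}$. Solve $\Gamma''=\kappa^{-2}\beta(\Gamma)$ with $\Gamma(0)=0$ and $\Gamma'(0)=(1-\kappa^{-2})^{1/2}$. Then $0<\Gamma'\le1$ and $s-C\le\Gamma(s)\le s_+$. The second term in \eqref{e.chain} vanishes unless $0<\phi<C\delta$. Hence $w$ is a subsolution for small $\delta$, and $w\le\phi_+\le v$ on $\pp P$.
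\end{proof}

\subsection{Limit flames and their supports}

\begin{lemma}\label{l.compact}
Every sequence $u_j$ of solutions with parameters and data as in Definition \ref{d.limit} has a subsequence converging locally uniformly on $\R^d\times[0,\infty)$. The limit is caloric where it is positive.
\end{lemma}

\begin{proof}
By Lemma \ref{l.regular} we only have to consider $t=0$. The heat flow of the data is an upper barrier. For a lower barrier at a point $x$, let $0<m<u_0(x)$ and $\phi(y,t)=m-A(|y-x|^2+2dt)$ on $\overline{B_1}(x)\times[0,m/(4dA)]$. This function is caloric and $|\nabla\phi|^2\ge2Am$ on its zero set. For large $A$, Lemma \ref{l.barrier}(ii) with $a=Q_+$ gives $u_j\ge\phi-o(1)$. The last assertion holds because $u_j$ is caloric in $\{u_j>\delta_j\}$.
\end{proof}

For a convergent sequence $u_j\to u$ we define
\begin{equation}\label{e.E}
E:=\{\xi\in\R^d\times[0,\infty)\ ;\ \textup{there is no neighborhood of $\xi$ on which $u_j/\delta_j\to0$ uniformly}\}.
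\end{equation}
This set is closed and contains $\{u>0\}$.

\begin{lemma}\label{l.support}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item Let $r>0$ be small, depending on $d$, $Q_-$ and $\max u_0$. If $u_j/\delta_j\to0$ uniformly on $\overline{B_{2r}}(x)\times\{t\}$, then the same is true on $\overline{B_r}(x)\times[t,t+r^3]$. In particular $E\cap\{t=0\}=\supp u_0\times\{0\}$, and $E\cap\{t\le T\}$ is compact for every $T$.
\item If $(x,t)\in E$ is a limit of points $(y,s)\notin E$ with $0<s<t$, then $(x,t)\in\overline{\{u>0\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Lemma \ref{l.barrier}(i) with $a=Q_-$, $\kappa=\frac12$ and $\theta$ arbitrarily small. Suppose that $\phi$ satisfies its hypotheses, and that $\pp P$ is covered by two compact sets, with $u<\phi$ on the first and $u_j/\delta_j\to0$ uniformly on the second. Then $u_j\le\delta_j\Gamma(\phi/\delta_j)$ in $P$ for large $j$. Since $\theta$ is arbitrary, $u_j/\delta_j\to0$ uniformly on compact subsets of $\{\phi<0\}$.

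(i) On $\overline{B_{2r}}(x)\times[t,t+r^3]$ take
\[
\phi(y,s)=c\big(e^{A(|y-x|^2-R(s))}-1\big),\qquad R(s)=3r^2-(2d+16Ar^2)(s-t),
\]
with $A=r^{-5/2}$ and $c=Q_-r^{3/2}/10$. This function is supercaloric, and $|\nabla\phi|\le4cAr<Q_-/2$ on its zero set. For small $r$ we have $R\ge2r^2$, and $\phi\ge c(e^{r^{-1/2}}-1)>\max u_0$ on the lateral boundary. This proves the first claim, and the others follow by iteration.

(ii) Suppose that $u$ vanishes near $(x,t)$. Then $u=0$ on a cylinder $\overline{B_{2r}}(y)\times[s,t']$ with $(y,s)\notin E$, $s<t<t'$ and $|x-y|<r$. For some $r_0<r$ we have $u_j/\delta_j\to0$ uniformly on $\overline{B_{2r_0}}(y)\times\{s\}$. Take $\phi=c(1-e^{-A(|\cdot-y|^2-R)})$, where $R$ is a smooth function of time with values in $[r_0^2,2r^2]$, $R(s)=r_0^2$ and $R(t)=2r^2$. The hypotheses hold if $A$ is large and then $c$ is small. Hence $(x,t)\notin E$, a contradiction.
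\end{proof}

\section{Homogenization of the flame propagation problem}\label{s.hom}

In this section we prove the main result, assuming the comparison principle.

\begin{proof}[Proof of Theorem \ref{t.main}]
By Lemma \ref{l.compact}, it suffices to show that there is only one $\tau$-limit with data $u_0$.

(i) Fix a point $\xi$, and let $I_\lambda$ be the smallest closed interval containing the values at $\xi$ of all $\tau$-limits with data $(g-\lambda)_+$. If $0<\mu<\lambda$, then $(g-\lambda)_+\prec(g-\mu)_+$, and Theorem \ref{t.comparison} gives $\max I_\lambda\le\min I_\mu$. Thus $I_\lambda$ is a point for all but countably many $\lambda$. We let $\xi$ range over a countable dense set and use the continuity of $\tau$-limits.

(ii) Spatial translates of $\tau$-limits are $\tau$-limits, as one sees by translating $u_j$ by elements of $\ep_j\Z^d$. So we may assume $x_0=0$. The map $v\mapsto r\,v\circ D_{1/r}$ takes solutions with parameters $(\ep,\delta)$ to solutions with parameters $(r\ep,r\delta)$, so it also preserves $\tau$-limits. If $u$ and $v$ both have data $u_0$, Theorem \ref{t.comparison} gives $u\le r\,v\circ D_{1/r}$ for all $r>1$. Hence $u\le v$, and by symmetry $u=v$. If $u_0\not\equiv0$ has convex superlevel sets, place the origin at a maximum point. For $x\in\supp u_0$ the value $u_0(x/r)$ is positive and at least $u_0(x)$, which gives the hypothesis.

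Finally, let $u^{\ep_j}$ be limit solutions of \eqref{e.fbp} with $\ep_j\to0$. Choose $\delta_j\le\ep_j/j$ so that the solution of \eqref{e.flame} is within $1/j$ of $u^{\ep_j}$ on $B_j\times[0,j]$. These solutions converge to the unique $0$-limit, and therefore so do the $u^{\ep_j}$.
\end{proof}

\section{The discrete comparison principle}\label{s.discrete}

Let $S$ be a finite set of labels and $M\ge1$. We consider sets $A,F\subset\Z^{d+1}\times S$ with
\[
|D_\ep X|\le M\ \textup{ for }(X,q)\in A,\qquad |D_{\ep'}x|\le M\ \textup{ for }(x,q)\in F,
\]
together with a function, called the rank, from $A$ to a totally ordered set. A \emph{pair} is a triple $(X,x,q)$ with $(X,q)\in A$ and $(x,q)\in F$. Its rank is that of $(X,q)$, and its \emph{gap} is $|D_\ep X-D_{\ep'}x|$.

\begin{theorem}\label{t.discrete}
Given $R_1\ge1$ and $\sigma\in(0,1)$ there is $\ep_0=\ep_0(d,|S|,M,R_1,\sigma)>0$ such that the following holds for all $\ep,\ep'<\ep_0$. Suppose that for every pair $(X,x,q)$ with gap at most $\sigma$ there are $k\in\Z^{d+1}$ and $q'\in S$ such that
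\begin{equation}\label{e.descent}
|k|\le R_1\quad\textup{and}\quad (X+k,x+k,q')\textup{ is a pair of strictly smaller rank}.
\end{equation}
Then no pair has gap at most $\sigma/2$.
\end{theorem}

We first describe the idea. If $\ep=\ep'$, a descent preserves the gap and the finiteness of $A$ gives the result. In general the displacement between the two sites drifts. When the label and the macroscopic positions repeat, however, we may combine either old site with the other new site. This lets us choose the sign of the drift across a given rational subspace, which plays the role of a facet. The exchange also causes an uncontrolled displacement along the facet. We undo that displacement by induction on the dimension.

For the rest of the section we suppose that a pair with gap at most $\sigma/2$ exists. Constants may depend on $d,|S|,M,R_1,\sigma$, but never on $A,F,\ep,\ep'$ or the rank.

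\subsection{Unwinding the time variable}
Let $L=\lfloor1/\ep\rfloor$, $L'=\lfloor1/\ep'\rfloor$, $h=\max\{1/L,1/L'\}$ and $n=d+2$. A \emph{lifted pair} is a triple $\pi=(X,x,q)$, with $X=(Y,a,c)$ and $x=(y,a',c')$ in $\Z^d\times\Z\times\Z$, such that
\[
0\le a'<L'\quad\textup{and}\quad\big((Y,a+Lc),(y,a'+L'c'),q\big)\textup{ is a pair}.
\]
It inherits the rank of this pair. Its \emph{offset} is
\[
z(\pi):=X/L-x/L'\in\R^n .
\]
Let $e$ be the unit vector in the direction of the coordinate $a$.

Lift the given pair so that $0\le a<L$, and let $\Omega$ be the closed ball of radius $\sigma/4$ around its offset. If $z(\pi)\in\Omega$, then $|a|\le3L$. It follows that $X/L$ and $x/L'$ are bounded, and that the gap of the underlying pair is at most $3\sigma/4+O(h)\le\sigma$. So \eqref{e.descent} applies. We add its time component to $a$ and $a'$ and, if necessary, carry one unit to $c$ and $c'$. This gives a lifted pair $(X',x',q')$ of smaller rank with
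\begin{equation}\label{e.step}
X'-X=p+JLe,\qquad x'-x=p+JL'e,\qquad p\in\Z^n,\ |p|\le R_1+1,\ J\in\{-1,0,1\}.
\end{equation}
The terms containing $J$ cancel in the offset.

\subsection{Half-lattices}
A \emph{half-lattice} is a set $H\subset\Z^n$ with $H+H\subset H$ and $H\cup(-H)=\Z^n$. Its \emph{neutral space} $V$ is the real span of the group $H\cap(-H)$. For $m\ge1$, let $K_m=K_m(H)$ be the convex cone generated by $V$ and $H\cap\overline{B_m}$. It is finitely generated, hence closed.

\begin{lemma}\label{l.half}
Let $H$ be a half-lattice and $m\ge1$.
\begin{enumerate}[label=(\roman*)]
\item There is a linear function $\gamma$, vanishing on $V$, with $\gamma\ge\dist(\cdot,V)$ on $K_m$.
\item For a unit vector $\nu\in V$, the set
\[
H^\nu:=(H\setminus V)\cup\{k\in V\cap\Z^n\ ;\ k\cdot\nu\ge0\}
\]
is a half-lattice contained in $H$. Its neutral space is $V^\nu=\operatorname{span}(V\cap\Z^n\cap\nu^\perp)$. There is $c_1>0$ such that $\nu\cdot k\ge c_1\dist(k,V^\nu)$ for all $k\in K_m(H^\nu)\cap V$.
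\end{enumerate}
\end{lemma}

\begin{proof}
If $k\in V\cap H$, then $ik\in H\cap(-H)$ for some integer $i\ge1$, and so $-k=-ik+(i-1)k\in H$. Hence $V\cap\Z^n=H\cap(-H)$. If $k,k'\in H$ and $k+k'\in V$, then $-k=k'-(k+k')\in H$. Therefore $(H\setminus V)+H\subset H\setminus V$.

It follows that no rational convex combination of the finite set $G=(H\cap\overline{B_m})\setminus V$ lies in $V$. Since $V$ is rational, no real convex combination does either. By separation there is a linear $\gamma$, vanishing on $V$, with $\gamma(k)\ge|k|$ on $G$. This proves (i).

The first two claims of (ii) follow from the first paragraph. Write an element of $K_m(H^\nu)\cap V$ as a nonnegative combination of generators. Applying $\gamma$ shows that generators outside $V$ have zero coefficient. The finitely many generators in $V\setminus V^\nu$ satisfy $\nu\cdot k>0$, which gives the last claim.
\end{proof}

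Given $H$, we call $\pi'=(X',x',q')$ an \emph{$(m,\mu)$-successor} of $\pi=(X,x,q)$ if $\rank\pi'\le\rank\pi$ and
\begin{equation}\label{e.successor}
X'-X=p+JLe+k,\qquad x'-x=p+JL'e-k'
\end{equation}
for some $p\in\Z^n$ with $|p|\le\mu$, some $J\in\Z$ and some $k,k'\in K_m$. In that case
\begin{equation}\label{e.offset}
z(\pi')-z(\pi)=\Big(\frac1L-\frac1{L'}\Big)p+\frac kL+\frac{k'}{L'}
\end{equation}
lies within $\mu h$ of $K_m$. When successors are composed, the bounds $\mu$ add and the larger $m$ is kept. A successor for $H^\nu$ is also a successor for $H$.

\subsection{Moving across a facet}
The next proposition says that the offset can always be moved transversally to $V$. The set $D$ allows us to stop this motion early, which is needed in the induction. We use the convention $\dist(\cdot,\emptyset)=\infty$.

\begin{proposition}\label{p.move}
For every half-lattice $H$ and $r>0$ there are $m\ge1$ and $\ell,h_0>0$ such that the following holds when $h<h_0$. Let $\pi$ be a lifted pair with offset $z_0$, where $\overline{B_{4r}}(z_0)\subset\Omega$. Let $D\subset\R^n$ satisfy $z_0\in D$ and $D-K_m\subset D$. Then $\pi$ has an $(m,m)$-successor $\pi'$ with $z(\pi')\in D\cap\overline{B_{4r}}(z_0)$ such that
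\begin{equation}\label{e.exit}
\dist(z(\pi'),\R^n\setminus D)\le mh\qquad\textup{or}\qquad\dist(z(\pi')-z_0,V)\ge\ell .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t.discrete}]
Apply the proposition to the lifted pair at the center of $\Omega$, with $H=\Z^n$, $r=\sigma/16$ and $D=\R^n$. Since $V=\R^n$, both alternatives in \eqref{e.exit} are impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.move}]
We argue by induction, assuming the result for all half-lattices whose neutral space has dimension less than $\dim V$. For $V=\{0\}$ this assumption is empty.

\medskip
\noindent\emph{Step 1: Steerable sets.}
Call $G\subset B_{4r}$ \emph{steerable} if there are $m,\ell,h_0$ with the following property. Let $h<h_0$, let $z_0$ be any point with $\overline{B_{4r}}(z_0)\subset\Omega$, and let $D-K_m\subset D$. Then every lifted pair with offset in $D\cap(z_0+G)$ has an $(m,m)$-successor $\pi'$, with offset in $D\cap\overline{B_{4r}}(z_0)$, which satisfies either \eqref{e.exit} or $|z(\pi')-z_0|\le r$.

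The property persists when $m$ is increased or $\ell,h_0$ are decreased. So finite unions of steerable sets are steerable. Let $\mathcal W$ be the union of all open steerable sets. Every compact subset of $\mathcal W$ is steerable. Since a lifted pair is its own successor, $\mathcal W$ contains $B_r$ and $B_{4r}\setminus V$. We claim that
\begin{equation}\label{e.claim}
\overline{B_{2r}}\subset\mathcal W .
\end{equation}
This is clear if $V=\{0\}$. Otherwise suppose, for a contradiction, that the closed set $\mathcal L=V\setminus\mathcal W$ meets $\overline{B_{2r}}$.

\medskip
\noindent\emph{Step 2: A point of $\mathcal L$ with a flat support.}
Consider $f=\dist(\cdot,\mathcal L)$ on $V\cap B_{r/4}$, where it is positive. The points with a unique nearest point in $\mathcal L$ form a $G_\delta$ set $\mathcal G$, which contains every point of differentiability of $f$. The unit vector $\nu(c)$ pointing from the nearest point to $c$ is continuous on $\mathcal G$ and equals $\nabla f$ almost everywhere. For each $k\in V\cap\Z^n$ the set $\{c\in\mathcal G\,;\,\nu(c)\cdot k=0\}$ is closed in $\mathcal G$, so its relative boundary is nowhere dense. By Baire's theorem, some $c\in\mathcal G$ lies on none of these boundaries.

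Let $\nu=\nu(c)$, and let $y=c-f(c)\nu\in\mathcal L$ be the nearest point. Then $|y|<3r$. If $k\in V\cap\Z^n$ is orthogonal to $\nu$, then $\nabla f\cdot k=0$ almost everywhere near $c$. Applying this to a basis of $V^\nu$, we find $r'\in(0,r/4)$ such that
\begin{equation}\label{e.flat}
f(c+v)=f(c)\quad\textup{for all }v\in V^\nu\textup{ with }|v|\le4r'.
\end{equation}
Since $\dim V^\nu<\dim V$, the induction hypothesis for $H^\nu$ and $r'$ gives constants $m',\ell'$. Let $K'=K_{m'}(H^\nu)$, let $\gamma'$ be the linear function of Lemma \ref{l.half}(i) for this cone, and let $c_1$ be as in Lemma \ref{l.half}(ii). Fix $0<s<\min\{\ell',2c_1f(c)\}$ and define the compact set
\[
\mathcal O:=\{k\in K'\ ;\ |k|\le4r',\ \gamma'(k)=s\}.
\]

We check that $y+\mathcal O\subset\mathcal W$. If $k\in\mathcal O\setminus V$, then $y+k\in B_{4r}\setminus V$. If $k\in\mathcal O\cap V$, write $k=v+k^\perp$ with $v\in V^\nu$ and $k^\perp\perp V^\nu$. Then $0<|k^\perp|\le s$ and $\nu\cdot k^\perp\ge c_1|k^\perp|$. By \eqref{e.flat},
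\[
|y+k-(c+v)|^2\le f(c)^2-2c_1f(c)|k^\perp|+|k^\perp|^2<f(c+v)^2 ,
\]
and so $y+k\notin\mathcal L$.

\medskip
\noindent\emph{Step 3: Proof of \eqref{e.claim}.}
Choose $\kappa>0$ with $|y|+\kappa<3r$ such that the compact set $G=y+\mathcal O+\overline{B_{2\kappa}}$ lies in $\mathcal W$. Then $G$ is steerable. We show that $B_\kappa(y)$ is steerable, which contradicts $y\in\mathcal L$.

Let $m$ be the sum of $m'$ and the constant associated with $G$. Let $z_0$ and $D$ be as in Step 1, and let $z(\pi)\in D\cap(z_0+B_\kappa(y))$. The set
\[
D':=D\cap\{z\ ;\ \gamma'(z-z(\pi))\le s\}
\]
contains $z(\pi)$ and satisfies $D'-K'\subset D'$. The induction hypothesis gives an $(m',m')$-successor $\pi'$ for $H^\nu$. The increment $w=z(\pi')-z(\pi)$ lies within $m'h$ of $K'$, and satisfies $|w|\le4r'$ and $\gamma'(w)\le s$. Hence $\dist(w,V^\nu)\le s+O(h)<\ell'$, and so $z(\pi')$ is within $m'h$ of the complement of $D'$.

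If it is within $m'h$ of the complement of $D$, we are done. Otherwise $\gamma'(w)=s+O(h)$. By compactness, $w$ is then within $\kappa$ of $\mathcal O$ once $h$ is small. Thus $z(\pi')\in D\cap(z_0+G)$, and we continue from $\pi'$ by the steerability of $G$. This proves \eqref{e.claim}.

\medskip
\noindent\emph{Step 4: A chain of optimal pairs.}
Let $m_1\ge R_1+1$ and $\ell$ be constants for the steerable set $\overline{B_{2r}}$. Partition $\R^n$ into congruent cubes of diameter $\omega\le r/4$, where also $\omega\le\frac12\dist(e,V)$ if $e\notin V$. The \emph{class} of $(X,x,q)$ consists of $q$ and the two cubes containing $X/L$ and $x/L'$. Each class is finite, and the offsets within a class differ by at most $r/2$. Lifted pairs with offset in $\Omega$ fall into at most $N$ classes, where $N$ does not depend on $h$.

Set $m=2Nm_1$, and take $\gamma$ from Lemma \ref{l.half}(i). If $e\notin V$, decrease $\ell$ so that $8\|\gamma\|\ell\le\dist(e,V)$. Let $\pi$ and $D$ be as in the proposition, and suppose that
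\begin{equation}\label{e.noexit}
\textup{no $(m,m)$-successor of $\pi$ with offset in $D\cap\overline{B_{4r}}(z_0)$ satisfies \eqref{e.exit}.}
\end{equation}
We construct $\pi_0=\pi,\pi_1,\dots,\pi_N$, where $\pi_i$ is an $(m,2im_1)$-successor of $\pi$ with offset in $D\cap\overline{B_r}(z_0)$.

Given $\pi_i$ with $i<N$, consider its $(m,0)$-successors which belong to its class and have offset in $D$. Among them choose $\hat\pi_i$ to maximize $\gamma(z)$ and, subject to this, to minimize the rank. Its offset lies in $\overline{B_{3r/2}}(z_0)$. By \eqref{e.noexit}, it is at distance greater than $mh$ from the complement of $D$. So one descent \eqref{e.step} from $\hat\pi_i$ strictly lowers the rank and leaves the offset in $D\cap\overline{B_{2r}}(z_0)$. Now apply the steerability of $\overline{B_{2r}}$ and call the result $\pi_{i+1}$. By \eqref{e.noexit}, its offset lies in $\overline{B_r}(z_0)$.

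\medskip
\noindent\emph{Step 5: The exchange.}
There are $i<j$ such that $\pi_i$ and $\pi_j$ belong to the same class. Write $\hat\pi_i=(X,x,q)$ and $\pi_j=(X',x',q)$. Then $\rank\pi_j<\rank\hat\pi_i$, and \eqref{e.successor} holds with $|p|\le m$.

We may take $J=0$. If $e\in V$, the terms containing $J$ can be absorbed into $k$ and $k'$. If $e\notin V$, note that both offsets are within $\ell$ of $z_0+V$ by \eqref{e.noexit}. Then \eqref{e.offset} gives
\[
\dist(k'/L',V)\le\gamma(k'/L')\le2\|\gamma\|\ell+O(h).
\]
Since $|x'-x|\le\omega L'$, we obtain $|J|\dist(e,V)\le\frac34\dist(e,V)+O(h)$. Hence $J=0$ for small $h$.

Both $(X',x,q)$ and $(X,x',q)$ are lifted pairs in the class of $\pi_i$. Their offsets are
\[
z(\pi_j)+\frac{p-k'}{L'}\qquad\textup{and}\qquad z(\pi_j)-\frac{p+k}{L}.
\]
These points lie in $D$, because $z(\pi_j)$ is at distance greater than $mh$ from the complement of $D$ and $D-K_m\subset D$. There are two cases.

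Case 1: $p\in H$. Then $X'-X=p+k\in K_m$, so $(X',x,q)$ is an $(m,0)$-successor of $\hat\pi_i$. Its value of $\gamma(z)$ is at least as large and its rank is smaller.

Case 2: $p\notin H$. Then $-p\in K_m\setminus V$ and $x-x'=k'-p\in K_m$, so $(X,x',q)$ is an $(m,0)$-successor of $\hat\pi_i$. Its value of $\gamma(z)$ is strictly larger.

Both cases contradict the choice of $\hat\pi_i$. So \eqref{e.noexit} is false.
\end{proof}

\section{Microscopic barriers}\label{s.patch}

In this section we turn pieces of one solution into barriers for another, at the cost of a factor $\Lambda>1$ in the slope. Fix $\tau\ge0$, $M$ and $\Lambda$, and let $P_R=\overline{B_R}\times[0,5]$.

A continuous function $\psi$ on $P_R$ is a \emph{barrier} with parameter $\tau''$ if, near each point of $P_R\setminus\pp P_R$, there is a classical supersolution of the cell equation with parameter $\tau''$ which lies above $\psi$ and agrees with it at that point. We call $(W,\zeta)$ \emph{admissible} with parameter $\tau'$ if $W$ is the minimum of finitely many nonnegative $M$-regular solutions of \eqref{e.cell} on $\R^d\times(-2,7)$, and $\zeta\in[0,1)^{d+1}$ satisfies $W(\zeta)\le\tau'$.

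Let $\eta\ge0$ be a smooth function of integral one supported in $B_r\times(0,r^2)$, where $r<1$, and let $\Phi$ be the heat kernel. For a small $c>0$ we set
\begin{equation}\label{e.profile}
\chi:=c\,\Phi*\eta,\qquad
\hat W:=\begin{cases}W*\eta-\theta&\textup{if }\tau=0,\\ W+(\Lambda-1)b\tau&\textup{if }\tau>0,\end{cases}
\qquad\phi:=\frac{\hat W-\chi(\cdot-\zeta)}{\Lambda},
\end{equation}
where $\theta$ is given by Lemma \ref{l.gradient}. We call $\phi$ the \emph{profile} of $(W,\zeta)$. The function $\chi(y,s)$ solves $(\pt_s-\Delta)\chi=c\eta$. It vanishes for $s\le0$, is positive for $s\ge1$, and tends to zero as $|y|\to\infty$, uniformly for $s\le5$.

\begin{lemma}\label{l.patch}
There are positive constants $r,c,\tau_0,C$, and strictly increasing functions $\Gamma_{\tau''}$ indexed by $\tau''>0$, with the following property. Let $\phi$ be the profile of an admissible $(W,\zeta)$ with $|\tau'-\tau|\le\tau_0$, and let $R\ge1$. Then $\phi$ is $C$-regular on $P_R$. If $\tau''$ is close enough to $\tau$, depending on $\phi$ and $R$, then $\psi=\Gamma_{\tau''}(\phi)$ is a barrier on $P_R$ with parameter $\tau''$, and
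\begin{equation}\label{e.patchbounds}
|\phi-\Lambda^{-1}W|\le C,\qquad|\psi-\phi|\le C,\qquad\psi\ge\tau''/C\qquad\textup{on }P_R .
\end{equation}
\end{lemma}

Note that the constants do not depend on $R$.

\begin{proof}
The regularity of $\phi$ and the first bound are clear from \eqref{e.profile}.

\emph{Case $\tau=0$.} Take $\tau_0\le\theta/8$ as in Lemma \ref{l.gradient}. Choose $r$ and $c$ so that $2Mr\le\theta/8$ and $\chi\le\theta$ for $s\le5$. On the support of $\eta(\cdot-\zeta)$ we have $W*\eta\le3\theta/8$, and so $\phi<0$. At a point where $\phi\ge0$, all the values of $W$ which enter the convolution exceed $\theta/2>\tau'$. There $W$ is a minimum of caloric functions. Hence $\phi$ is supercaloric near $\{\phi\ge0\}$.

At a point where $\phi=0$, these values of $W$ lie in $[\theta/2,3\theta]$. Lemma \ref{l.gradient} gives $|\nabla W|\le\Lambda^{1/2}Q$ almost everywhere in that range. After decreasing $r$ and $c$, the continuity of $Q$ gives $|\nabla\phi|<\Lambda^{-1/4}Q$ on $\{\phi=0\}$. We apply Lemma \ref{l.barrier}(i) with $a=Q$ and $\kappa=\Lambda^{-1/4}$, and set $\Gamma_{\tau''}=\tau''\Gamma(\cdot/\tau'')$. The remaining bounds follow from $\phi\ge-2\theta$ and the properties of $\Gamma$.

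\emph{Case $\tau>0$.} Let $\Gamma_{\tau''}$ be the identity. For small $c$, the profile is bounded below by a positive constant. The number $l(w)=b\tau+(w-b\tau)/\Lambda$ lies between $w$ and $b\tau$, so $\beta_\tau(l(w))\ge\beta_\tau(w)$. Fix $\omega>\tau$ with $l(\omega)<\tau$. Then
\begin{equation}\label{e.strict}
\beta_\tau(l(w))-\Lambda^{-1}\beta_\tau(w)\ge(1-\Lambda^{-1})\beta_\tau(l(w))\ge c_2>0\quad\textup{for }0\le w\le\omega .
\end{equation}
Choose $r$ and $\tau_0$ with $\tau+\tau_0+2Mr<\omega$, so that $W<\omega$ on the support of $\eta(\cdot-\zeta)$.

Given a point, let $w$ be a solution attaining the minimum $W$ there. The function $\tilde\phi=l(w)-\Lambda^{-1}\chi(\cdot-\zeta)$ lies above $\phi$ and agrees with it at that point. Moreover
\[
\pt_s\tilde\phi-\Delta\tilde\phi+Q^2\beta_{\tau''}(\tilde\phi)=Q^2\big(\beta_{\tau''}(\tilde\phi)-\Lambda^{-1}\beta_{\tau'}(w)\big)-\Lambda^{-1}c\,\eta(\cdot-\zeta).
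\]
If $w<\omega$ at the point, this is positive nearby by \eqref{e.strict}, provided $c$, $\tau_0$ and $|\tau''-\tau|$ are small. If $w\ge\omega$, both negative terms vanish nearby.
\end{proof}

\section{The parabolic comparison principle}\label{s.comparison}

Throughout this section $u_j\to u$ and $v_j\to v$ are sequences as in Definition \ref{d.limit}, with parameters $(\ep_j,\delta_j)$ and $(\ep_j',\delta_j')$ and with data $u_0\prec v_0$. We put $\tau_j=\delta_j/\ep_j$ and $\tau_j'=\delta_j'/\ep_j'$. The set $E$ is defined by \eqref{e.E}, and $\Za:=\{v=0\}$.

\subsection{Contact sets}
We regularize using the symmetric convex set
\[
\Ba:=\{(x,t)\ ;\ |x|^4+t^2\le\rho^4\},\qquad\Ba(\xi):=\xi+\Ba .
\]
The points $\xi\pm(0,\rho^2)$ are the \emph{top} and \emph{bottom poles} of $\Ba(\xi)$. At these points its boundary is flatter than any paraboloid. We write
\[
u^\rho(\xi):=\max_{\Ba(\xi)}u,\qquad v_\rho(\xi):=\min_{\Ba(\xi)}v,\qquad E^\rho:=E+\Ba,
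\]
and define $u_j^\rho$ and $v_{j,\rho}$ in the same way.

Fix $\Lambda\in(1,2)$ with $\Lambda^6u_0\prec v_0$. By Lemma \ref{l.support}(i) and continuity, for all small $\rho$ the inequality
\begin{equation}\label{e.order}
\Lambda^6u^\rho<v_\rho\quad\textup{on }E^\rho
\end{equation}
holds at time $2\rho^2$. Since $u^\rho=0$ outside $E^\rho$, Theorem \ref{t.comparison} follows if \eqref{e.order} persists for all later times. Suppose that it does not. Since $E^\rho$ is compact in bounded time intervals, there is a first time $t_0>2\rho^2$ at which it fails. The \emph{contact set} $\Ca\subset E^\rho\cap\{t=t_0\}$ is the nonempty compact set where this happens. By continuity,
\begin{equation}\label{e.weakorder}
\Lambda^6u^\rho\le v_\rho\quad\textup{on }\R^d\times[2\rho^2,t_0].
\end{equation}
From now on $M$ is a constant such that all $u_j$ and $v_j$ are $M$-regular for $t\ge\rho^2/2$.

\begin{lemma}\label{l.contact}
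Let $\xi\in\Ca$. Then $\Ba(\xi)$ meets both $E$ and $\Za$. Neither set contains an interior point or a pole of $\Ba(\xi)$.
\end{lemma}

\begin{proof}
Suppose that $v_\rho(\xi)=\Lambda^6u^\rho(\xi)>0$. Choose $\xi_1,\xi_2\in\Ba$ with $u^\rho(\xi)=u(\xi+\xi_1)$ and $v_\rho(\xi)=v(\xi+\xi_2)$. Near $\xi$, for $t\le t_0$,
\[
\Lambda^6u(\cdot+\xi_1)\le\Lambda^6u^\rho\le v_\rho\le v(\cdot+\xi_2).
\]
The outer functions are caloric and agree at $\xi$. By the strong maximum principle \eqref{e.order} fails before $t_0$, which is impossible. Hence $v_\rho(\xi)=0$, and the first claim follows.

Next we show that if $E$ or $\Za$ misses the interior of $\Ba(\xi)$, then it misses the top pole $(x,t_1)$. For $E$ this follows from Lemma \ref{l.support}(i), because $\overline{B_{2r}}(x)\times\{t_1-r^3/2\}$ lies in the interior for small $r$. For $\Za$, write $T=t_1-t$. The region $\{|y-x|^2\le8dT,\ 0<T\le T_0\}$ lies in the interior for small $T_0$. The function
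\[
T^{1/4}-\frac{|y-x|^2}{8d}\,T^{-3/4}
\]
is subcaloric there and vanishes on the lateral boundary. Since $v$ is positive and caloric in this region, we get $v(x,t_1-T)\ge cT^{1/4}$. By $M$-regularity, $v(x,t_1)$ cannot be zero.

Finally, suppose that one of the two sets contains a point $\xi'$ which is interior or the bottom pole. Then $\xi$ is an interior point or the top pole of $\Ba(\xi')$. So $\Ba(\xi')$ contains an initial piece of every segment leaving $\xi$ strictly backward in time. Let $\xi''\in\Ba(\xi)$ belong to the other set. Unless $\xi''$ is the top pole, $\Ba(\xi'')$ contains such a segment, namely the one ending at its own bottom pole. Then $E^\rho$ meets $\{v_\rho=0\}$ just before $t_0$, contrary to \eqref{e.order}. So the other set meets $\Ba(\xi)$ exactly at the top pole, which we have excluded. Thus both sets miss the interior and the bottom pole, and therefore also the top pole.
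\end{proof}

The next lemma compares the slopes of the two solutions down to the microscopic scale.

\begin{lemma}\label{l.slopes}
There are $s_0,a_0,\eta_0>0$, and for each $\xi\in\Ca$ a number $s\in[s_0,M]$, such that the following holds for all large $j$, uniformly in $\xi$. If $\xi'=(x',t')$ satisfies $|\xi'-\xi|\le\eta_0$ and $0\le a\le a_0$, then:
\begin{enumerate}[label=(\roman*)]
\item $u_j^\rho(\cdot,t')\le u_j^\rho(\xi')+\delta_j+\Lambda^{-4}sa$ on $\overline{B_a}(x')$;
\item if $v_{j,\rho}(\cdot,t')>\delta_j'$ on $B_a(x')$, then $v_{j,\rho}(\xi')\ge\Lambda^{-2}sa$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|t-t'|\le\rho^2$ let
\[
f(y,t)=f_{\xi'}(y,t):=|y-x'|-\big(\rho^4-(t-t')^2\big)^{1/4}.
\]
For $a\ge0$, the set $\{f\le a\}$ is the union of the sets $\Ba((y,t'))$ with $|y-x'|\le a$. By Lemma \ref{l.contact}, the poles of all $\Ba(\xi)$ with $\xi\in\Ca$ have a compact neighborhood $\mathcal P$ disjoint from $E\cup\Za$. Fix $T<\rho^2$ so close to $\rho^2$ that, for small $\ell$ and $\eta_0$, the \emph{caps} $\{f\le\ell,\ |t-t'|\ge T\}$ lie in $\mathcal P$.

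In the layer $\{|f|\le\ell,\ |t-t'|\le T\}$ we have $|\nabla f|=1$ and $|\pt_tf-\Delta f|\le C_*$, with $C_*$ independent of small $\ell$. Put $G(a)=a-C_*a^2$. Fix $\ell$ so small that $\Lambda^{-1/2}\le G'\le\Lambda^{1/2}$ on $[-\ell,\ell]$ and $M\ell\le\min_{\mathcal P}v$. Then $G(f)$ is supercaloric in the layer.

For $\xi=(x,t_0)\in\Ca$, let $m$ be the minimum of $v$ on $\{f_\xi\le-\ell,\ |t-t_0|\le T\}$, and set $s=m/\ell$. By Lemma \ref{l.contact} and compactness, $m$ has a positive lower bound. Also $m\le M\ell$, because $v$ has a zero on $\{f_\xi=0\}$ outside the caps. If $|y-x|\le\ell$, then $\Ba((y,t_0))$ contains $\{f_\xi\le-\ell\}$, so $v_\rho(y,t_0)\le m$. By \eqref{e.weakorder}, $u\le\Lambda^{-6}m$ on $\{f_\xi\le\ell\}$. Consequently, for small $\eta_0$ and large $j$:
\begin{itemize}
\item $u_j\le\Lambda^{-5}m$ on $\{f\le\ell\}$, and $u_j\le\delta_j$ on the caps;
\item $v_j\ge\Lambda^{-1/2}m$ on $\{f\le-\ell\}$ and on the caps.
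\end{itemize}

Since $u_j$ is subcaloric, the maximum principle in the part of the layer where $0\le f\le\ell$ gives
\[
u_j\le u_j^\rho(\xi')+\delta_j+\Lambda^{-5}m\,\frac{G(f)}{G(\ell)}\le u_j^\rho(\xi')+\delta_j+\Lambda^{-4}sf .
\]
Together with the bound on the caps, this proves (i) for $a\le\ell$.

Under the hypothesis of (ii), with $0<a\le\ell$, the function $v_j$ is caloric in $\{f<a\}$. In the part of the layer where $-\ell\le f\le a$ we obtain
\[
v_j\ge\Lambda^{-1/2}m\,\frac{G(a)-G(f)}{G(a)-G(-\ell)} .
\]
Hence $v_j\ge\Lambda^{-3/2}ma/(a+\ell)$ on all of $\Ba(\xi')$. This proves (ii) with $a_0=(\Lambda^{1/2}-1)\ell$.
\end{proof}

\subsection{The comparison principle for limit flames}

\begin{proof}[Proof of Theorem \ref{t.comparison}]
We show that the existence of $\Ca$ contradicts Theorem \ref{t.discrete}. The set $F$ will record the profiles of $v_j$, and the set $A$ will record the corresponding barriers which $u_j$ has reached.

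Decrease $\eta_0$ so that the closed $\eta_0$-neighborhood $\Na$ of $\Ca$ lies in $\{t>2\rho^2\}$. We take $j$ large and write $\ep=\ep_j$, $\ep'=\ep_j'$. Below, $C$ denotes constants depending only on $d,Q,\beta,\tau,M,\Lambda$.

\medskip
\noindent\emph{Step 1: Convolution by lattice translations.}
Define
\[
U(Y):=\max_{k\in\Z^{d+1},\ D_\ep k\in\Ba}\frac{u_j(D_\ep(Y+k))}{\ep},\qquad
W(Y):=\min_{k\in\Z^{d+1},\ D_{\ep'}k\in\Ba}\frac{v_j(D_{\ep'}(Y+k))}{\ep'} .
\]
These are a finite maximum and a finite minimum of $M$-regular solutions of the cell equation, with parameters $\tau_j$ and $\tau_j'$ respectively. Moving each coordinate of a point of $\Ba$ toward zero keeps it in $\Ba$. Rounding in this way gives
\begin{equation}\label{e.round}
|U-\ep^{-1}u_j^\rho\circ D_\ep|\le C,\qquad|W-\ep'^{-1}v_{j,\rho}\circ D_{\ep'}|\le C .
\end{equation}
Call $\zeta$ a \emph{sink} if $W(\zeta)\le\tau_j'$. The same rounding shows that
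\begin{equation}\label{e.sink}
\textup{if }v_{j,\rho}(D_{\ep'}Y)\le\delta_j',\textup{ then there is a sink $\zeta$ with }|\zeta-Y|_\infty<1 .
\end{equation}

\medskip
\noindent\emph{Step 2: Labels and ranks.}
Let $\chi$ be as in Lemma \ref{l.patch}. Let $r_0$ be the constant in \eqref{e.r0} below. It depends only on $C$, $\Lambda$ and $s_0$. Put
\[
c_0:=\min\{\chi(y,t)\ ;\ |y|\le r_0,\ 1\le t\le5\}>0 .
\]
Choose $R\ge r_0+\sqrt d$ so large that, with $P=P_R$,
\begin{equation}\label{e.chi}
\chi(\cdot-\zeta)\le c_0/2\quad\textup{on }\pp P\textup{ for all }\zeta\in[0,1)^{d+1}.
\end{equation}
The profiles of all admissible $(W,\zeta)$ with $|\tau'-\tau|\le\tau_0$ are bounded and equicontinuous on $P$. Choose finitely many of them, $\{\phi_q\}_{q\in S}$, so that every profile is within $\min\{1,c_0/(5\Lambda)\}$ of one of these on $P$. This family does not depend on $j$. For large $j$, each $\psi_q=\Gamma_{\tau_j}(\phi_q)$ is a barrier with parameter $\tau_j$.

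Consider all $x\in\Z^{d+1}$ such that $D_{\ep'}x\in\Na$ and $x+[0,1)^{d+1}$ contains a sink. For each of them choose such a sink $\zeta_x$ and a label $q(x)$ with
\begin{equation}\label{e.label}
\Big|\phi_{q(x)}(Y)-\frac{\hat W(x+Y)-\chi(x+Y-\zeta_x)}{\Lambda}\Big|\le\min\Big\{1,\frac{c_0}{5\Lambda}\Big\}\quad\textup{for }Y\in P .
\end{equation}
Let $F$ be the set of all these $(x,q(x))$. By \eqref{e.patchbounds},
\begin{equation}\label{e.psiW}
|\psi_{q(x)}-\Lambda^{-1}W(x+\cdot)|\le C\quad\textup{on }P .
\end{equation}

Let $\sigma>0$ be small. Define $A$ as the set of $(X,q)\in\Z^{d+1}\times S$ with $D_\ep X\in\Na$ for which some $Y\in P$ satisfies
\begin{equation}\label{e.reach}
U(X+Y)\ge\psi_q(Y)\quad\textup{and}\quad D_\ep(X+Y)\in\{t\le t_0+\sigma\}.
\end{equation}
The rank of $(X,q)$ is the lexicographic minimum, over all such $Y$, of
\[
\big(\textup{time coordinate of }X+Y,\ \phi_q(Y)\big)\in\R^2 .
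\]
Every minimizing $Y$ lies on $\pp P$. Indeed, $U(X+\cdot)<\psi_q$ in $P$ at earlier times. If $Y\notin\pp P$, a solution attaining the maximum in $U$ would touch a classical supersolution lying above $\psi_q$ at $Y$. The strong maximum principle would then give $U(X+\cdot)=\psi_q$ at earlier times.

\medskip
\noindent\emph{Step 3: Pairs with small gap are close to the contact set.}
By \eqref{e.reach} and $\psi_q\ge\tau_j/C$, we have $u_j\ge\delta_j/C$ somewhere in $\Ba(D_\ep(X+Y))$. So, as $j\to\infty$, the points $D_\ep X$ coming from $A$ accumulate only in $\Na\cap E^\rho\cap\{t\le t_0+\sigma\}$. The points $D_{\ep'}x$ coming from $F$ accumulate only in $\{v_\rho=0\}$. Moreover
\[
\Na\cap E^\rho\cap\{t\le t_0\}\cap\{v_\rho=0\}=\Ca .
\]
By compactness we can fix $\sigma<\min\{1,\eta_0\}$ with the following property. For large $j$ and every pair $(X,x,q)$ with gap at most $\sigma$, both $D_\ep X$ and $D_{\ep'}x$ lie within $\eta_0/2$ of one point $\xi\in\Ca$.

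\medskip
\noindent\emph{Step 4: The descent property.}
Let $(X,x,q)$ be such a pair, and let $s$ be the number associated with $\xi$ in Lemma \ref{l.slopes}. Let $Y\in\pp P$ attain the rank, and put $Z=x+Y$. By regularity, $W(Z)\le CR$.

Let $\xi'=(x',t')=D_{\ep'}(Z-(0,3))$, and let $a$ be the distance from $x'$ to $\{v_{j,\rho}(\cdot,t')\le\delta_j'\}$. Lemma \ref{l.slopes}(ii) and \eqref{e.round} give
\[
\Lambda^{-2}s\min\{a,a_0\}\le\ep'(W(Z)+C).
\]
So $a<a_0$ for large $j$. Applying \eqref{e.sink} at a nearest point, we find $(x+k,q')\in F$ whose chosen sink $\zeta'=\zeta_{x+k}$ has the following properties. The time coordinates of $Z-\zeta'$ and of $Z-(x+k)$ lie in $[1,5]$, and the spatial distance $r$ between $Z$ and $\zeta'$ satisfies
\begin{equation}\label{e.lower}
W(Z)\ge\Lambda^{-2}sr-C .
\end{equation}
In particular $|k|\le R_1$, with $R_1$ independent of $j$. For large $j$, all the macroscopic points used in this step are therefore within $\eta_0$ of $\xi$.

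We claim that $(X+k,q')$ belongs to $A$ and has smaller rank than $(X,q)$. Suppose not. The point $X-x+\zeta'$ lies in $X+k+P$ and is strictly earlier than $X+Y$. Hence, by \eqref{e.psiW},
\[
U(X-x+\zeta')<\psi_{q'}(\zeta'-x-k)\le C .
\]
Lemma \ref{l.slopes}(i), together with \eqref{e.round} and the regularity in time, now gives
\[
U(X+Y)\le\Lambda^{-4}sr+C .
\]
On the other hand, \eqref{e.reach}, \eqref{e.psiW} and \eqref{e.lower} give $U(X+Y)\ge\Lambda^{-3}sr-C$. Therefore
\begin{equation}\label{e.r0}
r\le r_0:=\frac{C}{(\Lambda^{-3}-\Lambda^{-4})s_0}.
\end{equation}
None of the constants in this computation depends on $R$, so the choice in Step 2 is legitimate.

It follows that $Y-k\in P$ and $\chi(Z-\zeta')\ge c_0$, while $\chi(Z-\zeta_x)\le c_0/2$ by \eqref{e.chi}. By \eqref{e.label},
\[
\phi_{q'}(Y-k)\le\frac{\hat W(Z)-\frac45c_0}{\Lambda}<\frac{\hat W(Z)-\frac7{10}c_0}{\Lambda}\le\phi_q(Y).
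\]
Since $\Gamma_{\tau_j}$ is increasing, $U(X+Y)\ge\psi_{q'}(Y-k)$. So $(X+k,q')$ satisfies \eqref{e.reach} at the same point $X+Y$, with a smaller value of the profile. Its rank is smaller, contrary to our supposition. This proves \eqref{e.descent}.

\medskip
\noindent\emph{Step 5: Existence of a pair with small gap.}
Fix $\xi\in\Ca$, and take $\xi_E\in E$ and $\xi_\Za\in\Za$ in $\Ba(\xi)$. By Lemma \ref{l.contact} neither is a pole. So each is a limit of earlier points in the interior of $\Ba(\xi)$, and these points lie outside $E\cup\Za$.

There are points $\xi_j\to\xi_\Za$ with $v_j(\xi_j)\le\delta_j'$. Otherwise $v$ would be caloric near $\xi_\Za$, and would vanish in a backward neighborhood by the strong maximum principle. Then $v_{j,\rho}(\xi+\xi_j-\xi_\Za)\le\delta_j'$, and \eqref{e.sink} gives $(x_j,q_j)\in F$ with $D_{\ep'}x_j\to\xi$.

By Lemma \ref{l.support}(ii), $\xi_E\in\overline{\{u>0\}}$. So $u^\rho(\xi'')>0$ at some $\xi''$ with $|\xi''-\xi|<\sigma/4$. Choose $X_j\in\Z^{d+1}$ with $D_\ep X_j\to\xi''$. By \eqref{e.round}, $U(X_j)\to\infty$, so $(X_j,q_j)$ satisfies \eqref{e.reach} with $Y=0$.

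For large $j$, the pair $(X_j,x_j,q_j)$ has gap at most $\sigma/2$. Since $S$, $\Na$, $R_1$ and $\sigma$ do not depend on $j$, this contradicts Theorem \ref{t.discrete}. Hence \eqref{e.order} holds for all $t\ge2\rho^2$, and letting $\rho\to0$ gives $u\le v$.
\end{proof}

\appendix

\section{Some regularity estimates}

We use the following theorem of Caffarelli \cite{C95}; see also \cite[Section 2]{CLW}. If $0\le u\le M_0$ satisfies
\[
0\le\Delta u-\pt_tu\le\frac{A}{\delta}\,1_{\{0<u<\delta\}}
\]
in a cylinder, with $\delta\le1$, then $|\nabla u|$ is bounded on each compactly contained cylinder by a constant depending only on $d$, $M_0$, $A$ and the two cylinders.

\begin{lemma}\label{l.regular}
For each $t_1>0$ there is $M=M(d,Q_+,\beta,\max u_0,t_1)$ such that solutions of \eqref{e.flame} with $\delta\le1$ are $M$-regular on $\R^d\times[t_1,\infty)$.
\end{lemma}

\begin{proof}
The theorem just quoted gives $|\nabla u|\le M_1$. Let $m(t)$ be the average of $u(\cdot,t)$ against a standard mollifier supported in $B_r(x)$, so that $|m(t)-u(x,t)|\le M_1r$. The equation gives
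\[
|m'|\le\frac Cr+\frac C\delta\,1_{\{m\le\delta+2M_1r\}} .
\]
If $r\le\delta$, then $m$ is $C/r$-Lipschitz. If $r>\delta$, then so is $\max\{m,(1+2M_1)r\}$. In both cases $|u(x,t+r^2)-u(x,t)|\le Cr$.
\end{proof}

\begin{lemma}\label{l.gradient}
Given $M$ and $\Lambda>1$, there are $\theta\in(0,1)$ and $\tau_0\in(0,\theta/8]$ with the following property. Let $w\ge0$ be an $M$-regular solution of \eqref{e.cell} in $B_1(y)\times(s-1,s+1)$, with $\tau'\le\tau_0$. If $\theta/2\le w(y,s)\le3\theta$, then $|\nabla w(y,s)|\le\Lambda^{1/2}Q(y)$.
\end{lemma}

\begin{proof}
Consider all sequences of nonnegative $M$-regular solutions $w_k$, with parameters $\tau_k$, defined in $B_{r_k}(y_k)\times(s_k-r_k^2,s_k+r_k^2)$, such that
\[
m_k:=w_k(y_k,s_k)\to0,\qquad\tau_k/m_k\to0,\qquad r_k/m_k\to\infty .
\]
Let $\ell\le M/Q_-$ be the supremum of $\limsup|\nabla w_k(y_k,s_k)|/Q(y_k)$ over these sequences. If the lemma fails, then $\ell>1$. By a diagonal argument, the ratio converges to $\ell$ along some such sequence.

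Passing to a subsequence, $Q(y_k)\to Q_0$, and the functions $m_k^{-1}w_k(y_k+m_ky,s_k+m_k^2s)$ converge locally uniformly on $\R^{d+1}$ to a function $w$ with $w(0,0)=1$. In $\{w>0\}$ the limit is caloric and the gradients converge. By the definition of $\ell$ we have $|\nabla w|\le\ell Q_0$ there, with equality at the origin. Rotate so that $\nabla w(0,0)=\ell Q_0e_1$. The strong maximum principle for $\pt_1w$ gives $\nabla w=\ell Q_0e_1$, and hence $\pt_sw=0$, along every backward segment from the origin in $\{w>0\}$. Thus
\[
w=1+\ell Q_0y_1\quad\textup{on }\{s<0,\ 1+\ell Q_0y_1\ge0\}.
\]

After a translation, $w(0,0)=0$ and $w\ge\ell Q_0(y_1)_+$ near the origin. Fix $Q_0<a<a'<\ell Q_0$ and let
\[
\phi(y,s)=a'y_1+(d+1)y_1^2-|y|^2-s^2+c .
\]
In a small cylinder centered at the origin, $\phi$ is subcaloric and $|\nabla\phi|>a$. If $c>0$ is small, then $\phi<w$ on its parabolic boundary. For large $k$, the rescaled solutions are supersolutions of the equation in Lemma \ref{l.barrier}, with the constant coefficient $a$ and $\delta=\tau_k/m_k\to0$. Part (ii) of that lemma gives $w(0,0)\ge c$, a contradiction.
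\end{proof}

\end{document}
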